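# Mattila's intersection problem in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B\subset\mathbb R^2$ be Borel sets with $\dim A+\dim B>2$. We prove that, for almost every $g\in O(2)$, the set $A-gB$ has positive area, and $A\cap(gB+z)$ has the conjectured dimension for a set of $z$ of positive measure. The main step is an $L^1$ smoothing estimate for fractal families of lines in $\mathbb R^3$.

## 1. Introduction

Write $\dim$ for Hausdorff dimension. Let $A,B\subset\mathbb R^n$ be Borel sets with $\dim A+\dim B>n$. Mattila's intersection problem [M4, (1.8)] asks whether, for every $\gamma>0$ and almost every $g\in O(n)$,
$$\dim\big(A\cap(gB+z)\big)\ge \dim A+\dim B-n-\gamma$$
for a set of $z$ of positive measure. Kahane and Mattila proved this when dilations are also allowed; see [M1, M4]. For rigid motions of the plane, the best known results were the following.

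* The answer is yes if one of the dimensions exceeds $3/2$ (Mattila [M2]), or if $\dim A+\frac12\dim B>2$ (Mattila [M3, M4], using Wolff's circular decay estimate).
* Pham, Shen and Tran [PST] proved in October 2026 that $\dim(A-gB)\ge\min\{\dim A+\dim B,2\}$ for almost every $g$. They obtained positive area when both dimensions exceed $(\sqrt{13}-1)/2\approx1.303$, and in a related asymmetric region.

Even the positivity of $|A-gB|$ remained open in the full range. We settle the planar problem.

**Theorem 1.** *Let $A,B\subset\mathbb R^2$ be Borel sets with $\mathcal H^{s_1}(A)>0$, $\mathcal H^{s_2}(B)>0$ and $s_1+s_2>2$. For almost every $g\in O(2)$,*
$$\dim\big(A\cap(gB+z)\big)\ge s_1+s_2-2$$
*for a set of $z$ of positive Lebesgue measure. In particular $|A-gB|>0$.*

The bound is sharp, because almost every intersection has dimension at most $\dim(A\times B)-2$ [M4].

Theorem 1 follows from a result about lines. Identify $\ell=(p,v)\in\mathbb R^2\times\mathbb R^2$ with the line $\{(t,\ell(t))\}\subset\mathbb R^3$, where $\ell(t)=\pi_t(\ell)=p+tv$. Let $P_R$ be a Littlewood–Paley projection to frequencies $|\xi|\sim R$ in $\mathbb R^2$.

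**Theorem 2.** *Let $\varepsilon>0$, and let $\lambda$ be a measure on the unit ball of $\mathbb R^4$ such that*
$$\lambda(\ell_0+K\times K)\le |K|^{1+\varepsilon}\tag{1}$$
*for every $\ell_0\in\mathbb R^4$ and every rectangle $K\subset\mathbb R^2$ centred at $0$. Then:*

(a) *There is $c=c(\varepsilon)>0$ such that $\int_0^1\|P_R\,\pi_t\lambda\|_{1}\,dt\lesssim_\varepsilon R^{-c}$.*

(b) *For almost every $t\in[0,1]$, the measure $\pi_t\lambda$ has a density in $L^p$, where $p=p(\varepsilon)>1$.*

(c) *For almost every $t\in[0,1]$ and $\pi_t\lambda$-almost every $z$, we have $\dim(\operatorname{supp}\lambda\cap\pi_t^{-1}z)\ge2\varepsilon$.*

By (b), the union of the lines in the support of a nonzero $\lambda$ has positive volume. Besicovitch sets show that this fails for $\varepsilon=0$.

**Method.** We follow the scheme of Harris's intersection theorem in the Heisenberg group [H], which builds on [M3]. One localises the measure and splits its projection into low and high frequencies. A Kakeya-type estimate controls the low frequencies outside a set of polynomially small mass. For the high frequencies it suffices to have a smoothing estimate near $L^1$. As in [H], we also select scales at which the measure looks regular.

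Harris obtains his smoothing estimate from variable coefficient local smoothing. Here its place is taken by Theorem 2(a), whose proof occupies Sections 4–7. The heart of that proof is an inverse theorem: if an oscillating function has large averages along a well-distributed family of lines, then the lines concentrate in planes. We use grains in the spirit of Katz, Łaba and Tao [KLT], and the maximal density factoring of [WZ, GWZ].

We do not use the recently announced proof of Falconer's conjecture (see [ILLLR]). The exponent $c$ is not explicit, and we do not treat $n\ge3$.

## 2. Two tools

**Theorem A** (Wang–Zahl [WZ]; in this form [GWZ, Theorem 1.1]). *For every $\beta>0$ there is $\eta>0$ such that the following holds for small $d$. Let $\mathbb T$ be a set of $d$-tubes in $\mathbb R^3$ with $\sum_{T\subset U}|T|\le d^{-\eta}|U|$ for every convex set $U$. If the sets $Y(T)\subset T$ satisfy $\sum|Y(T)|\ge d^\eta\sum|T|$, then $|\bigcup Y(T)|\ge d^\beta\sum|T|$.*

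**Theorem B** (Bourgain [B]; this form follows from the main theorem of [OSS]). *For every $\theta>0$ there are $n\in\mathbb N$ and $\eta>0$ such that the following holds for large $|\xi|$. If $\mu$ is a probability measure on $[-1,1]$ with $\mu(J)\le|\xi|^\eta|J|^\theta$ for all intervals with $|J|\ge1/|\xi|$, then $|\int e^{i\xi x_1\cdots x_n}\,d\mu^{n}|\le|\xi|^{-\eta}$.*

We need a weighted form of Theorem A. Similar sampling arguments appear in [GWZ, PST]. Let $|\mu|$ denote total mass. Let $\Delta_d(\mu)$ be the supremum of $\mu(\ell_0+K\times K)/|K|$ over all $\ell_0$ and all rectangles $K$ with both sides at least $d$. Up to constants, it suffices to use a fixed family of $d^{-O(1)}$ *test sets* $\ell_0+K\times K$.

**Lemma 3.** *For every $\beta>0$ there is $\eta>0$ such that the following holds for small $d$. Let $\mu$ be a finite measure on the unit ball of $\mathbb R^4$. Let $E\subset[0,1]\times\mathbb R^2$ be a Borel set whose $t$-slices are unions of squares of the $d$-grid. Then*
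$$(\mu\times dt)\{(\ell,t):(t,\ell(t))\in E\}\le d^\eta|\mu|+d^{-\beta}\Delta_d(\mu)|E|.$$

*Proof.* Suppose the left side exceeds $d^\eta|\mu|$, and put $M=|\mu|/(d^2\Delta_d(\mu))$. It suffices to prove $|E|\ge d^{2+\beta}M$. The lines that spend time at least $d^\eta/2$ in $E$ have mass at least $d^\eta|\mu|/2$. The $d$-tube around each of them meets $E$ in volume $\gtrsim d^{2+\eta}$. If $M\le d^{-\beta/2}$, one such tube suffices.

Otherwise, take a Poisson sample of these lines with intensity $\mu/(d^2\Delta_d(\mu))$. By Chernoff's bound, some sample has $\gtrsim d^\eta M$ lines, of which each test set contains $\lesssim\log(1/d)|K|/d^2$. Discarding repetitions loses a logarithmic factor.

If the tubes around $\ell$ and $\ell_0$ lie in a convex set $U$, then convexity gives $\ell(i)-\ell_0(i)\in2(U_{1/2}-U_{1/2})$ for $i=0,1$. Here $U_{1/2}$ is the slice at $t=1/2$, which has area $\lesssim|U|$. Hence $\sum_{T\subset U}|T|\lesssim\log(1/d)|U|$. Apply Theorem A with $\beta/2$ and $Y(T)=T\cap E$. ∎

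## 3. From smoothing to intersections

In this section we assume Theorem 2(a).

*Proof of Theorem 2(b).* We have $\|P_R\pi_t\lambda\|_\infty\lesssim R^2$. Hence $\int_0^1\|P_R\pi_t\lambda\|_p^p\,dt\lesssim R^{-c+2(p-1)}$. For $p$ close to $1$, the Littlewood–Paley series therefore converges in $L^p(dt\,dz)$. ∎

*Proof of Theorem 2(c).* Let $Q\subset\mathbb R^4$ be a dyadic cube of side $2^{-k}$, and let $f_Q(t,\cdot)$ be the density of $\pi_t(\lambda|_Q)$. Put $d=2^{-Mk}$, and let $f_Q^\flat$ be the average of $f_Q(t,\cdot)$ over the squares of the $d$-grid. The measure $\lambda|_Q$ satisfies (1). So (a) and Bernstein's inequality give, for a large constant $M$,
$$\|f_Q-f_Q^\flat\|_{L^1(dt\,dz)}\lesssim\sum_{R\ge1\text{ dyadic}}\min(1,Rd)R^{-c}\lesssim2^{-5k}.$$

Truncating the sides of $K$ at $O(2^{-k})$ in (1) shows that $\Delta_d(\lambda|_Q)\lesssim2^{-2\varepsilon k}$. Fix $\gamma>0$, and put
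$$\Lambda=2^{-(2\varepsilon-\gamma)k},\qquad E=\{f_Q^\flat>\Lambda\},\qquad \mathfrak m=\int_Ef_Q\ge\Lambda|E|.$$
Lemma 3 with $\beta=\gamma/(2M)$ gives $\mathfrak m\le d^\eta\lambda(Q)+O(2^{-\gamma k/2})\mathfrak m$. For large $k$ it follows that
$$\int_{\{f_Q>2\Lambda\}}f_Q\le\mathfrak m+2\|f_Q-f_Q^\flat\|_1\lesssim d^\eta\lambda(Q)+2^{-5k}.$$

Sum over the $O(2^{4k})$ cubes and apply the Borel–Cantelli lemma. For almost every $(\ell,t)$ and all large $k$, the cube $Q\ni\ell$ satisfies $f_Q(t,\ell(t))\le2\Lambda$.

The conditional measure of $\lambda$ on $\pi_t^{-1}z$ gives $Q$ the mass $f_Q(t,z)/f(t,z)$, where $f$ is the density of $\pi_t\lambda$. By the mass distribution principle, almost every fibre has dimension at least $2\varepsilon-\gamma$. Let $\gamma\to0$. ∎

*Proof of Theorem 1.* The change of variables and the product estimate below are as in [PST]. Take Frostman measures $\mu_1,\mu_2$ of exponents $s_1,s_2$, compactly supported in $A,B\subset\mathbb C$. Let $\lambda$ be the image of $\mu_1\times\mu_2$ under $(a,b)\mapsto(a-b,-i(a+b))$. Then
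$$\ell(t)=(1-it)(a-g_tb),\qquad g_t=\frac{1+it}{1-it}.$$

Let $K$ have sides $r_1\le r_2$, and suppose $\ell\in\ell_0+K\times K$. Then $a$ lies in a fixed disc of radius $O(r_2)$. Given $a$, two orthogonal components of $b$ lie in intervals of length $r_1$. So this set has mass $\lesssim r_2^{s_1}r_1^{s_2}$, and by symmetry mass $\lesssim r_1^{s_1}r_2^{s_2}$. Taking the geometric mean and normalising gives (1) with $2\varepsilon=s_1+s_2-2$.

The fibre of $\operatorname{supp}\lambda$ over $(1-it)z$ is bi-Lipschitz equivalent to a subset of $A\cap(g_tB+z)$. Theorem 2(b),(c) therefore prove the claim for almost every rotation with angle in $[0,\pi/2]$. Replacing $B$ by its images under the eight symmetries of a square covers $O(2)$. ∎

## 4. Entropy and boxes

### Conventions

We prove Theorem 2(a) by contradiction along a sequence $\delta\to0$. From now on all objects vary along this sequence, except the parameters used as exponents.

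Write $x\lessapprox y$ if $x\le\delta^{-o(1)}y$, uniformly over the probability space, and $x\approx y$ if this holds in both directions. Put $\lg s=\lim\log s/\log(1/\delta)$, so that $\lg\delta^j=-j$. Scales are rounded to powers of $2$, and $[x]_s$ is $x$ rounded down to the grid of side $s$.

A quantity is *negligible* if it is $O(\delta^c)$ for some $c>0$. An event is negligible if its probability is. To *refine* is to pass to a subsequence and condition on an event of probability $\gtrapprox1$. We can refine to any event that is not negligible.

We often use *diagonalisation*: if for every $\gamma>0$ some refinement satisfies certain bounds with loss $\delta^{-\gamma}$, then some refinement satisfies them with loss $\delta^{-o(1)}$.

For a random variable $Y$ with $\delta^{-O(1)}$ values, write $H(Y)=s$ if $Y$ takes $\lessapprox\delta^{-s}$ values, each with probability $\lessapprox\delta^{s}$. We use the following facts.

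* Once $H(Y)$ exists, no refinement changes it.
* By dyadic pigeonholing, $H(Y)$ exists on some refinement. By diagonalisation this holds for countably many variables at once. We make such refinements without comment.
* $H$ is a limit of normalised Shannon entropies. So $H(Y|Z)=H(Y,Z)-H(Z)$ obeys the usual entropy inequalities.
* After discarding an event of probability $o(1)$, every value of $Y$ has probability $\approx\delta^{H(Y)}$. We call this *trimming* $Y$.

We say that $Y$ *determines* $Z$ if each value of $Y$ is compatible with $\lessapprox1$ values of $Z$. In that case $H(Z|Y)=0$. We say that $Y$ determines $x$ *within* $s$ if it determines $[x]_s$.

### Boxes

Let $\lambda$ be a probability measure on a bounded set of lines. We work on refinements of $\lambda\times dt$, with $t\in[0,1]$. Write
$$\ell(s)=(y(s),z(s)),\qquad v=(e,m),\qquad X=(t,\ell(t)),\qquad\tau=[t]_{\delta^2}.$$

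An *$(a,b,L)$-box* is a random variable $W$ with $\delta^{-O(1)}$ values. Each value specifies a dyadic interval $I$ of length $L$, a line $(y_0,z_0)$, a *slope* $\alpha$, and possibly further labels. We require that $t\in I$ and
$$|y(s)-y_0(s)|\lessapprox b,\qquad|z(s)-z_0(s)-\alpha(y(s)-y_0(s))|\lessapprox a\qquad(s\in I).\tag{2}$$
We call $a$ the thickness and $b$ the width. The box confines $X$ to a region of volume $\approx|W|:=abL$. It determines $e$ within $b/L$, and $m-\alpha e$ within $a/L$. Define
$$\operatorname{cost}(W)=H(W)+\lg|W|.$$

A variable is *$L$-static* if it is a function of $(\ell,[t]_L)$. A box of length $L$ is *static* if it is $L$-static.

The dimensions of a box can be changed by factors between $\delta^\gamma$ and $\delta^{-\gamma}$ at an extra cost $O(\gamma)$. To do so, record the new time interval, and record the affine functions in (2) more accurately by a factor $\delta^{O(\gamma)}$.

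To *rescale* $W$, map $I$ to $[0,1]$, and use the two expressions in (2), divided by $b$ and $a$, as spatial coordinates. For $d<1$, the *cell* $C$ consists of $W$, $\tau$, and the $d$-square containing the rescaled point $\ell(\tau)$. Put $|C|=\delta^2d^2ab$.

**Lemma 4.** *Let $W$ be a static $(a,b,L)$-box with slope $\alpha$. Suppose $\lg d<0$ and $dL\ge\delta^2$. After refining by an $L$-static event, there is a static $(a',b',L)$-box $W'$ with slope $\alpha'$, having $W$ as a label, such that*
$$da\lessapprox a'\lessapprox a,\qquad db\lessapprox b'\lessapprox b,\qquad|\alpha'-\alpha|\lessapprox\min\{a/b',\,a'/(db)\},\tag{3}$$
*and the following hold.*

(i) *For each $\beta>0$, the values of $C$ with probability greater than $\delta^{\operatorname{cost}(W')-\beta}|C|$ have negligible total probability.*

(ii) *On every further refinement,*
$$\operatorname{cost}(W')\le H(C)+\lg|C|\le\operatorname{cost}(W),\qquad H(C|W')\ge\lg(|W'|/|C|).$$

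*Proof.* For each value of $W$, let $\mu$ be the rescaled restriction of $\lambda$ to the lines occurring with that value. Then $\sum L|\mu|\le1$. Repeatedly choose a test set maximising the *density*, which is its remaining $\mu$-mass divided by $|K|$, and remove the lines in it. This divides $\mu$ into $\delta^{-O(1)}$ pieces of nonincreasing density. Let $W'$ record $W$ and the piece containing $\ell$.

Each $K$ is comparable to a parallelogram with two vertical sides. It contains a disc of radius $\sim d$ and has diameter $\lessapprox1$. This gives (3). Pigeonhole so that $a'$ and $b'$ are fixed and all the densities lie in one interval $[D,2D)$.

The values of $W'$ correspond to disjoint sets of $(\lambda\times dt)$-measure $\approx LD|W'|/|W|$. Therefore $\delta^{\operatorname{cost}(W')}\approx LD/|W|$.

Replace each $\mu$ by the sum of its retained pieces. The greedy choice gives $\Delta_d(\mu)\lesssim D$. Call a cell *heavy* if the retained lines give it $(\lambda\times dt)$-measure greater than $\delta^{-\beta/2}LD|C|/|W|$. For one value of $W$, let $\mathfrak m$ be the total rescaled measure of the heavy cells.

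A rescaled line moves a distance $\lessapprox d$ during one $\tau$-interval. So the heavy cells are captured by a set $E$ as in Lemma 3, with $D|E|\lessapprox\delta^{\beta/2}\mathfrak m$. That lemma gives $\mathfrak m\le\delta^{\eta}|\mu|+\mathfrak m/2$ for some $\eta>0$. Summing over the values of $W$ proves (i).

By (i), $H(C)\ge\operatorname{cost}(W')-\lg|C|$ on every refinement. This gives the first and last inequalities of (ii). The remaining one holds because each value of $W$ has $\lessapprox|W|/|C|$ cells. ∎

## 5. A line test

The next lemma treats families of lines that are invariant under vertical translation.

**Lemma 5.** *Let $N=\delta^{-\nu}$, with $\nu>0$, and let $\theta>0$. Let $h$ be a function on $[0,1]\times\mathbb R^2$ with $|h|\lesssim1$, whose frequencies $\zeta$ in the last variable satisfy $|\zeta|\sim N$. Let $(e,q,w)$ be a random vector of size $\lessapprox1$ such that:*

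(a) *the law of $(e,q)$ is $\lessapprox\sigma\times dq$, where $\sigma$ is a probability measure with $\sigma(J)\lessapprox|J|^\theta$ for all intervals with $|J|\ge N^{-3}$;*

(b) *for every value of $(e,q,w)$, we have $|\int_0^1h(s,q+es,c+ws)\,ds|\gtrapprox1$ for a set of $|c|\lessapprox1$ of measure $\gtrapprox1$.*

*Then there are constants $\alpha,\beta$, with $|\alpha|\lessapprox1$, such that $|w-\alpha e-\beta|\lessapprox1/N$ with probability $\gtrapprox1$.*

*Proof.* The hypotheses survive refinement. After each refinement we discard those $e$ at which the law of $e$ has density less than $1/2$ with respect to $\sigma$. Then $q$ has conditional density $\lessapprox1$ given $e$.

By Bernstein's inequality, (b) survives a change of $w$ by $\varrho/N$, for a small enough $\varrho\approx1$. Consequently, whenever $w$ is within $\lessapprox1/N$ of a function of $(e,q)$, we may pigeonhole the error and assume that $w$ equals that function plus a constant.

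**Step 1: a bilinear inequality.** Use cutoffs at a large scale $\approx1$, with compact Fourier support in the last variable, to arrange $\|h\|_2\lessapprox1$. By (b) and Plancherel's theorem in $c$, there is $|\zeta|\sim N$ for which the operator
$$TF(e,q,w)=\int\chi(s)^{1/2}F(s,q+es)e^{i\zeta ws}\,ds$$
has norm $\gtrapprox1$ from $L^2(\mathbb R^2)$ to $L^2$ of the probability space. Here $\chi\ge1_{[0,1]}$ is a fixed smooth bump.

Divide the range of $e$ into intervals $J$ of equal length $\approx1$, and put $T_J=1_{e\in J}T$. By (a), $\|T_J\|^2\lessapprox|J|^\theta$. Choose the length so small that the equal and adjacent blocks of $TT^*$ contribute at most $\|T\|^2/2$ to its norm. Then $\|T_JT_{J'}^*\|\gtrapprox1$ for some $J,J'$ at distance $\gtrapprox1$.

This block has kernel
$$\frac{\chi(s_*)}{|e-e'|}\,e^{i\zeta(w-w')s_*},\qquad s_*=\frac{q'-q}{e-e'}.$$
Expanding the smooth amplitude in a Fourier series writes it as a sum of product functions, with coefficients of total size $\lessapprox1$. So the unimodular kernel alone has norm $\gtrapprox1$. Its top singular functions are $\lessapprox1$ pointwise. Hence, with primes denoting an independent copy,
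$$\Big|\mathbb E\,f(e,q,w)\,g(e',q',w')\exp\frac{i\zeta(w-w')(q'-q)}{e-e'}\Big|\gtrapprox1\tag{4}$$
for some $|f|\le1_{e\in J}$ and $|g|\le1_{e'\in J'}$. We can derive (4) afresh on any refinement.

**Step 2: $w$ is affine in $q$.** Add independent uniform noise of size $\varrho/N$ to $w$ before deriving (4). Then $u=(q,\zeta w)$ has conditional density $\lessapprox1$ given $e$. Put
$$B(u,u')=u_1u_2'+u_2u_1',\qquad\Phi_{e'}(v)=\big|\mathbb E[e^{iB(v,u')}\mid e']\big|^2.$$
By Plancherel's theorem in $q'$,
$$\int\Phi_{e'}(v_1,v_2)\,dv_2\lessapprox1\qquad\text{for every }v_1.\tag{5}$$

The phase in (4) equals $(B(u,u')-u_1u_2-u_1'u_2')/(e-e')$. Let $V$ be the difference of two copies of $u$ that are conditionally independent given $e$. By Cauchy–Schwarz,
$$\mathbb E\,1_{e\in J}1_{e'\in J'}\,\Phi_{e'}\big(V/(e-e')\big)\gtrapprox1.$$
Apply Cauchy–Schwarz again to duplicate $e'$, and use (a) to discard close pairs. For a set of $e_1\in J'$ of probability $\gtrapprox1$, we find $e_0\in J'$ with $|e_0-e_1|\gtrapprox1$ and
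$$\mathbb E\,1_{e\in J}\,\Phi_{e_0}\Big(\frac V{e-e_0}\Big)\Phi_{e_1}\Big(\frac V{e-e_1}\Big)\gtrapprox1.$$

Fix such a pair. Let $F_i$ be the restriction of $\Phi_{e_i}$ to a rectangle $\{|v_1|\lessapprox1,\ |v_2|\lessapprox N\}$ containing all these arguments. By (5), $\|F_i\|_2^2\le\|F_i\|_1\lessapprox1$. Define
$$\rho=\frac{e-e_0}{e-e_1},\qquad DF(v)=\mathbb E[F(\rho v)\mid e\in J].$$
Since $V$ has conditional density $\lessapprox1$, we get $\langle F_0,DF_1\rangle\gtrapprox1$, and so $\|DF_1\|_2\gtrapprox1$. The spectral theorem and Jensen's inequality then give $\langle(D^*D)^nF_1,F_1\rangle\gtrapprox1$ for each fixed $n$.

Let $\Pi$ be a product of $n$ copies of $\rho$ and $n$ copies of $1/\rho$, all independent. Let $U$ be the difference of two independent copies of $u$ given $e=e_1$. Since $\rho\approx1$, we conclude that
$$1\lessapprox\int F_1(v)\,\mathbb E\,\Phi_{e_1}(\Pi v)\,dv=\int F_1(v)\,\mathbb E\,e^{i\Pi B(v,U)}\,dv.$$

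On $J$ we have $|d\rho/de|\approx1$, so the law of $\rho$ inherits the non-concentration in (a). Also $|B(v,U)|\lessapprox N$. Take $n$ from Theorem B, and apply that theorem after dilating by a factor $\approx1$. For each $\gamma>0$, the contribution of $|B(v,U)|\ge N^\gamma$ is then negligible. By (5), so is the contribution of $|v_1|\le N^{-\gamma}$.

Letting $\gamma\to0$ slowly, we find $v$ with $|v_1|\gtrapprox1$ such that $|v_1U_2+v_2U_1|\lessapprox1$ with probability $\gtrapprox1$. Fix one of the two copies defining $U$. Given $e=e_1$, the variable $w$ is then within $\lessapprox1/N$ of an affine function of $q$, with probability $\gtrapprox1$.

All bounds are uniform in $e_1$. After refining we may therefore assume $w=c_eq+d_e$.

**Step 3: the coefficients.** Derive (4) again. For fixed $e,e'$, the only term of the phase that involves both $q$ and $q'$ is $\zeta(c_e+c_{e'})qq'/(e-e')$. By Plancherel's theorem, the expectation in $q,q'$ is $\lessapprox(N|c_e+c_{e'}|)^{-1/2}$. So $|c_e+c_{e'}|\lessapprox1/N$ with probability $\gtrapprox1$.

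Fix $e'$ and refine, so that $|c_e-c_*|\lessapprox1/N$ for a constant $c_*$. Repeating the last argument on this refinement gives $|2c_*|\lessapprox1/N$. We may thus assume $w=d_e$.

Derive (4) once more. Its phase is now $\xi(q'-q)$, where $\xi=\zeta(d_e-d_{e'})/(e-e')$. For some fixed $e'$, the function $\varphi(\xi)=\mathbb E[g\,e^{i\xi q'}\mid e']$ has modulus $\gtrapprox1$ at this $\xi$ for a set of $e\in J$ of probability $\gtrapprox1$.

The function $\varphi$ has $L^2$ norm and Lipschitz constant $\lessapprox1$, so it is this large on only $\lessapprox1$ unit intervals. Hence $\xi$ lies in one unit interval with probability $\gtrapprox1$. Since $|\xi/\zeta|\lessapprox1$, the lemma follows. ∎

## 6. The inverse theorem

**Proposition 6.** *Let $\lambda$ be a probability measure on a bounded set of lines. Let $|h|\lesssim1$, and let each $h(t,\cdot)$ have Fourier support in $\{|\xi_y|\lesssim1/\delta,\ |\xi_z|\sim1/\delta\}$. Suppose that, for some $\kappa,\theta>0$, the following hold for $\lambda\times dt$.*

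(H1) *$|\int_0^1h(s,\ell(s))\,ds|\gtrapprox1$ for $\lambda$-almost every $\ell$.*

(H2) *$\psi(j)=H([e]_{\delta^j})$ exists for $0\le j\le\kappa$, and $\psi(j)=\theta j+o(j)$ as $j\to0$.*

(H3) *Let $\sigma$ be the law of $[e]_{\delta^\kappa}$. For every $\beta>0$, the law of $([e]_{\delta^\kappa},X)$ is at most $\delta^{-\beta}\sigma\times dX$ plus a measure of negligible mass.*

*Then some refinement carries a $(\delta,1,1)$-box of cost $0$.*

We consider the largest scale at which the lines lie in flat pieces of thickness $\delta$. Steps 1–3 produce a filled box of larger thickness. Steps 4–7 use it to obtain vertical translation invariance, and then apply Lemma 5 to enlarge the flat pieces.

*Proof.* The function $\psi$ is nondecreasing, $1$-Lipschitz, and positive for $j>0$. We first refine so that:

(P1) for every rational $i\in[0,1]$, the average of $h(s,\ell(s))$ over the dyadic $\delta^i$-interval containing $t$ has modulus $\gtrapprox1$;

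(P2) the law of $([e]_{\delta^\kappa},X)$ is $\lessapprox\sigma\times dX$.

For (P1), note that an interval with a large average has a proportion $\gtrapprox1$ of subintervals with large averages. Iterate through finitely many scales and diagonalise. For (P2), let $\beta\to0$ slowly in (H3).

Property (P2) has the following consequence on every refinement.

**(E)** *If $Y$ determines $e$ within $\delta^j$, where $0\le j\le\kappa$, and confines $X$ to a set of volume $\lessapprox V$, then $H(Y)+\lg V\ge\psi(j)$.*

Indeed, each value of $Y$ has probability $\lessapprox\delta^{\psi(j)}V$. In particular, all costs are nonnegative.

A *grain of size $r$* is a $(\delta,r,r)$-box of cost $0$ on some refinement. The $\delta$-cubes give a grain of size $\delta$. By resizing and diagonalisation, there is a least $i\in[0,1]$ for which a grain $G$ of size $r=\delta^i$ exists. We suppose $i>0$ and derive a contradiction.

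Pass to the refinement carrying $G$, and let $\alpha$ be its slope. If $|\alpha|\ge\delta^{-j}$ on a refinement, with $j>0$, then $G$ determines $e$ within $\delta^j$, contrary to (E). So we may assume $|\alpha|\lessapprox1$.

Put $\Gamma=4/\theta$ and $j^+=\max\{j'\le\kappa:\psi(j')=\psi(j)\}$. Below, $k$ lies in an interval $(0,k_*)$ so short that
$$k<i,\qquad(\Gamma+2)k<\min(\kappa,1),\qquad\psi(\Gamma k)>3k,\qquad j^+\le\Big(1+\frac1{4\Gamma}\Big)j\ \text{ for }j\le\Gamma k.$$
This is possible by (H2).

For $0\le j\le\Gamma k$ and $L=\delta^{-k}r$, call $(k,j)$ *admissible* on a refinement if there is an $L$-static variable $\bar\alpha$ with
$$|\alpha-\bar\alpha|\lessapprox\phi:=\delta^{1-j}/r.$$
We round $\bar\alpha$ to $\phi\mathbb Z$, so that $G$ determines $\bar\alpha$.

### Step 1. Every refinement has a further refinement on which $(k,\Gamma k)$ is admissible.

Trim $G$. By (P2), a set of volume $V$ then contains the regions of $\lessapprox V/|G|$ values of $G$.

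Let $I$ be the $L$-interval containing $t$. For each pair $(\ell,I)$, choose one value $G'$ that $G$ takes along $\ell$ over $I$. Its slope $\alpha'$ is $L$-static. If $\bar\alpha=\alpha'$ works on no refinement, we can refine so that $|\alpha-\alpha'|\sim\omega$ for a constant $\omega\ge\delta^{1-\Gamma k}/r$.

Throughout $I$, the box $G$ determines $z-\alpha y$ within $\delta L/r$. Likewise $G'$ determines $z-\alpha'y$. This has two consequences.

First, given $G$, the region of $G'$ lies in a set of volume $\lessapprox L^2\omega r$. So $H(G'|G)\le\lg(L^2\omega r/|G|)$.

Second, $(G,G')$ determines $y(s)$ on $I$ within $\delta L/(r\omega)$. It therefore determines $e$ within $\delta^{\Gamma k}$, and it confines $X$ to volume $\lessapprox\delta^2L/\omega$.

Since $|G|=\delta r^2$ and $G$ has cost $0$, (E) gives
$$\psi(\Gamma k)\le\lg\Big(\frac{L^2\omega r}{\delta^2r^4}\cdot\frac{\delta^2L}{\omega}\Big)=3k.$$
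This contradicts the choice of $k$.

### Step 2. A cost estimate.

Let $(k,j)$ be admissible, and put $t_0=[t]_L$. Choose $a,b$ with
$$\lg(a/\delta)>0,\qquad a\le L/\delta,\qquad\delta^\kappa L\le b\le L,\qquad b\phi\lessapprox a.$$
Define a static $(a,b,L)$-box with slope $\bar\alpha$ by
$$W=\big(t_0,\ \bar\alpha,\ [y(t_0)]_b,\ [e]_{b/L},\ [(z-\bar\alpha y)(t_0)]_a,\ [m-\bar\alpha e]_{a/L}\big).$$
Apply Lemma 4 with $d=\delta/a$. We claim that the resulting box satisfies
$$\operatorname{cost}(W')\le\psi\big(\lg(L/b)\big)+\max\{0,\lg(\delta L/(ra))\}.\tag{6}$$

Consider $Y=(G,\tau,[y(\tau)]_{db},[e]_{b/L})$. Since $db\lessapprox\delta/\phi\le r$ and $|C|=\delta^3db$, we have
$$H(Y)+\lg|C|\le\psi(\lg(L/b)).$$
The variable $Y$ determines $(z-\bar\alpha y)(\tau)$ within $\delta+\phi\,db\lessapprox\delta$. It determines $m-\bar\alpha e$ within $\delta/r+\phi b/L\lessapprox\delta/r+a/L$.

Recording $[m-\bar\alpha e]_{a/L}$ therefore adds entropy at most the last term of (6), after which $C$ is determined. Lemma 4(ii) gives (6).

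### Step 3. A thick box.

For admissible $(k,j)$ and $0<\gamma<k$, use Step 2 with
$$a=\delta^{1-k+\gamma},\qquad b=\delta^{j+2\gamma}L.\tag{7}$$
Then $\operatorname{cost}(W')\le\psi(j)+3\gamma$.

*Claim. On some refinement, for some such $k,j,\gamma$, the thickness $a'$ of $W'$ satisfies $\lg(a'/\delta)>0$.*

Suppose not. Whenever $(k,j)$ is admissible, let $\gamma\to0$ and diagonalise. On a further refinement we get a static $(\delta,\delta^{j'}L,L)$-box of cost at most $\psi(j)$, where $j\le j'\le j+k$. Call it a *thin box for $(k,j)$*. By (3), its slope is at most $\delta^{-O(1)}$ in modulus.

By (E), $\psi(j')\le\psi(j)$. If $j=0$, then $j'=0$, and we have a grain of size $L$. So $(k,0)$ is never admissible. We also regard $G$ as a thin box for $(0,0)$.

Let $W_1,W_2$ be thin boxes for $(k_1,j_1)$ and $(k_2,j_2)$, where $k_1\le k_2$ and $j_1\le j_2$. We show that, after refining, their slopes satisfy
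$$|\alpha_1-\alpha_2|\lessapprox\delta^{1+k_1-j_2^+}/r.\tag{8}$$
Let $x=[X]_{\delta^M}$ for a large constant $M$. For $l=1,2$, counting cubes and using (E) gives
$$H(W_l,x)\le3M+\psi(j_l)\le H(x,[e]_{\delta^{j_l}}).$$
Since $W_l$ determines $[e]_{\delta^{j_l}}$, it follows that $H(W_l\mid x,[e]_{\delta^{j_l}})=0$. Hence $H(W_1,W_2,x)\le3M+\psi(j_2)$.

Each $W_l$ determines $m-\alpha_le$ within $\delta^{1+k_1}/r$. Suppose $|\alpha_1-\alpha_2|\ge\delta^{1+k_1-j''}/r$ on a refinement, where $j_2^+<j''\le\kappa$. Then $(W_1,W_2)$ determines $e$ within $\delta^{j''}$. Now (E) gives $\psi(j'')\le\psi(j_2)$, which is false. This proves (8).

Fix $k$. By Step 1 and diagonalisation, there is a least $j$ such that $(k,j)$ is admissible on some refinement. We know that $j>0$. Take a thin box $W_2$ for $(k,j)$. By Step 1, refine further to get a thin box $W_1$ for $(j/(2\Gamma),j/2)$.

Apply (8) to the pairs $(G,W_1)$ and $(W_1,W_2)$. Both $(j/2)^+$ and $j^+-j/(2\Gamma)$ are at most $\tilde\jmath=(1-\frac1{4\Gamma})j$. Hence $|\alpha-\alpha_2|\lessapprox\delta^{1-\tilde\jmath}/r$. Since $\alpha_2$ is $L$-static, this contradicts the minimality of $j$. The claim is proved.

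From now on, $k,j,\gamma,L,\phi,\bar\alpha,a,b,d,W,C,W'$ are those given by the claim.

### Step 4. A slab slightly larger than a grain.

Choose $k_0>0$ such that $L_0=\delta^{-k_0}r$ is a rational power of $\delta$ and
$$10(\Gamma+1)k_0\le\min\{\gamma,\lg(a'/\delta)\}.\tag{9}$$
Put $\phi_0=\delta^{1-\Gamma k_0}/r$. Apply Step 1 to $k_0$, and then Step 2 with dimensions $(\phi_0L_0,L_0,L_0)$. By (6), we obtain a static box $S$ of cost $0$.

By (E), its width is $\approx L_0$. By (3), its slope satisfies $|\alpha_S-\alpha|\lessapprox\phi_0$. Write its thickness as $N\delta$, with $N=\delta^{-\nu}$. There is no grain of size $L_0$, so
$$0<\nu\le(\Gamma+1)k_0.$$

For each value of $S$, introduce coordinates $(s,\tilde y,\tilde z)$ as follows. Translate $t$ and $y$ by constants and divide them by $L_0$. Let $\tilde z$ be the second expression in (2), divided by $N\delta$. Our line becomes
$$\tilde y=q+es,\qquad\tilde z=c+ws,\qquad0\le s\le1,$$
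with the same $e$, and with $|q|,|c|,|w|\lessapprox1$. The function $h$ becomes a function $h_S$ with $\tilde z$-frequencies of size $\sim N$. By (P1), its integral along this segment has modulus $\gtrapprox1$. Put
$$\bar e=[e]_{N^{-4}},\qquad\bar q=[q]_{N^{-4}},\qquad\bar w=[w]_{N^{-2}},\qquad\bar c=[c]_{1/N}.$$

### Step 5. Removing high horizontal frequencies.

Decompose $h_S=h_S^\flat+\sum_Fh_{S,F}$ into bounded pieces. Here $h_S^\flat$ has $\tilde y$-frequencies $\lesssim N^3$, and $h_{S,F}$ has $\tilde y$-frequencies $\sim F\ge N^3$. There are $O(\log(1/\delta))$ dyadic values of $F$.

Extend these functions by zero for $s\notin[0,1]$. Put $T=N/F$ and
$$A_{\bar e}f(s,\tilde y,\tilde z)=\int_0^1f(s+Tu,\tilde y+Tu\bar e,\tilde z)\,du.$$
Since $T+FTN^{-4}+NT\lesssim1/N$, Bernstein's inequality gives
$$\Big|\int_0^1h_{S,F}(s,q+es,c+ws)\,ds\Big|\lessapprox\int_0^1|A_{\bar e}h_{S,F}|(s,q+es,c+ws)\,ds+\frac1N.\tag{10}$$

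The multiplier of $A_{\bar e}$ is $O((1+T|\xi_s+\bar e\xi_{\tilde y}|)^{-1})$. For $|\xi_{\tilde y}|\sim F$, its mean square with respect to $\sigma$ is $\lessapprox\delta^{\psi(\nu)}$, by (H2). Apply Plancherel's theorem after inserting a Schwartz cutoff in $(\tilde y,\tilde z)$ with bounded Fourier support. It follows that the $\sigma$-average of $\int|A_{\bar e}h_{S,F}|^2$ over the rescaled region is negligible, uniformly in $S$ and $F$.

The regions of the values of $S$ have total volume $\lessapprox1$, because $S$ has cost $0$. Since $S$ is static, we may integrate (10) against the original measure $\lambda\times dt$, over all pairs $(\ell,[t]_{L_0})$ for which $S$ is defined. By (H3) with small $\beta$ and Cauchy–Schwarz, the result is negligible. This remains true after summing over $F$.

Discarding a negligible event, we conclude that
$$\Big|\int_0^1h_S^\flat(s,q+es,c+ws)\,ds\Big|\gtrapprox1.\tag{11}$$

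### Step 6. Vertical invariance.

We prove that
$$H(\bar c\mid S,\bar e,\bar q,\bar w)\ge\nu.\tag{12}$$
Let $\omega=db=\delta^{1+\gamma}/\phi$ be the width of the cell $C$. By (9),
$$|\bar\alpha-\alpha_S|\lessapprox\phi+\phi_0\lessapprox\delta/\omega.\tag{13}$$
Define a taller cell
$$C^+=\big(W,\ \tau,\ [y(\tau)]_\omega,\ [(z-\bar\alpha y)(\tau)]_{N\delta}\big).$$
By (3), and since $a'\ge N\delta$, it takes $\lessapprox|W'|/(N|C|)$ values given $W'$. Lemma 4(ii) therefore gives $H(C\mid W',C^+)\ge\nu$.

Next we show that $H(S|C^+)=0$. Put $\alpha^*=[\bar\alpha]_{\delta/\omega}$ and
$$Q=\big(\tau,\ \alpha^*,\ [y(\tau)]_\omega,\ [(z-\alpha^*y)(\tau)]_{N\delta}\big).$$
Then $C^+$ determines $Q$. By (13), so does $(S,\tau,[y(\tau)]_\omega)$. Also $Q$ confines $X$ to volume $\lessapprox N\delta^3\omega$. Hence, by (E),
$$H(S,Q)\le H(S)+\lg\frac{L_0^2}{\delta^2\omega}=-\lg(N\delta^3\omega)\le H(Q).$$
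So $H(S|C^+)=0$. With $\Xi=(W',C^+,S)$, we now have $H(C|\Xi)\ge\nu$.

The variable $\Xi$ determines $e$ and $q$ within $\delta^\gamma$. By (7) and (13), it determines $m-\alpha_Se$ within
$$\frac aL+\frac\delta\omega\cdot\frac bL\sim\frac{\delta^{1+\gamma}}r.$$
So it determines $w$ within $\delta^{\gamma-k_0}/N$. By (9), $\Xi$ determines $(S,\bar e,\bar q,\bar w)$.

Finally, $(\Xi,\bar c)$ determines $(z-\alpha_Sy)(\tau)$ within $\delta$, and so by (13) it determines $C$. Therefore
$$\nu\le H(C|\Xi)\le H(\bar c\,|\,\Xi)\le H(\bar c\mid S,\bar e,\bar q,\bar w).$$

### Step 7. A larger grain.

Trim $(S,\bar e,\bar q,\bar w)$. By (12), each of its values occurs with $\gtrapprox N$ values of $\bar c$. The function $h_S^\flat$ is $O(N^3)$-Lipschitz in $\tilde y$ and $O(N)$-Lipschitz in $\tilde z$. So (11) gives hypothesis (b) of Lemma 5 for $h_S^\flat$ and $(\bar e,\bar q+\xi,\bar w)$, where $\xi$ is independent and uniform on $[0,N^{-4}]$.

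Now trim $S$, so that each value has probability $\approx|S|$. The variable $(S,\bar e,\bar q)$ confines $X$ to volume $\lessapprox N^{-4}|S|$. Thus (P2) and (H2) give hypothesis (a), conditionally on each value of $S$, with exponent $\theta/2$ if $k_0$ is small enough.

The conclusion of Lemma 5 holds uniformly in $S$, as we see by applying it to the worst value at each $\delta$. After refining, there are functions $\alpha_1,\beta_1$ of $S$ with
$$|\alpha_1|\lessapprox1,\qquad|w-\alpha_1e-\beta_1|\lessapprox1/N.$$
Along the segment, $\tilde z-\alpha_1\tilde y-\beta_1s$ is therefore within $\lessapprox1/N$ of $c-\alpha_1q$. So $(S,[c-\alpha_1q]_{1/N})$ is a $(\delta,L_0,L_0)$-box of entropy at most $H(S)+\nu$, and hence of cost $0$. This is a grain of size $L_0$, contradicting the choice of $r$. ∎

## 7. Proof of Theorem 2(a)

We may assume $\varepsilon\le1$. If (a) fails, there are $\delta=1/R\to0$ and measures satisfying (1) with $\int_0^1\|P_R\pi_t\lambda\|_1\,dt\gtrapprox1$.

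Split $P_R$ into boundedly many angular pieces, rotate, and dualise. This gives $|h|\lesssim1$, with frequencies in $\{|\xi_y|\le|\xi_z|/2,\ |\xi_z|\sim1/\delta\}$, such that $\int|\int_0^1h(s,\ell(s))\,ds|\,d\lambda\gtrapprox1$. After restricting and normalising, $\lambda$ is a probability measure satisfying (H1) and
$$\lambda(\ell_0+K\times K)\lessapprox|K|^{1+\varepsilon}.\tag{14}$$
We will localise to obtain (H2) and (H3). Put
$$\kappa=\varepsilon^2/20,\qquad u=\delta^\kappa,\qquad\rho=\delta^{2\kappa/\varepsilon}=\delta^{\varepsilon/10}.$$

**Equidistribution.** Apply Lemma 4 to the $(u,u,1)$-box $W=[\ell]_u$, with $d=\delta^2/u$. Put $c_0=\operatorname{cost}(W')$. By (14) and Lemma 4(ii),
$$2\varepsilon\kappa\le\varepsilon\lg(1/|W'|)\le c_0\le\operatorname{cost}(W)\le2\kappa.$$
So $|W'|\gtrapprox\rho$, and both sides of the rectangular cross-section of $W'$ are $\gtrapprox\rho$.

Let $x=(\tau,[\ell(\tau)]_{\delta^2})$. The variables $([v]_u,x)$ and $C$ determine each other. Lemma 4(i) gives the following statement, which persists under refinement.

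$(*)$ *For each $\beta>0$, outside a negligible event depending on $(\ell,\tau)$, every value of $([v]_u,x)$ has probability at most $\delta^{c_0+6-\beta}$.*

From now on we refine only by $\rho$-static events. First arrange that the average of $h$ along $\ell$, over the $\rho$-interval containing $t$, has modulus $\gtrapprox1$.

Put $t_0=[t]_\rho$ and $Q=(t_0,[\ell(t_0)]_\rho)$. Given $W'$, the variable $Q$ takes $\lessapprox|W'|/\rho^3$ values. Together with $(*)$, this gives
$$H(Q,[v]_u)=c_0-\lg\rho^3.$$
Since $H(Q)\le-\lg\rho^3$, we get $H([v]_u|Q)\ge c_0>0$.

**Choosing a regular scale.** One of $[e]_u$ and $[e-m]_u$ has positive entropy given $Q$. The shear $y\mapsto y-z$ preserves (14) and the conditions $|\xi_y|\lesssim|\xi_z|\sim1/\delta$. So we may assume $H([e]_u|Q)>0$.

The function $\psi_0(j)=H([e]_{\delta^j}|Q)$ is defined for rational $j$ by refinement, and then for all $j\in[0,\kappa]$ by approximation. It is nondecreasing and Lipschitz, with $\psi_0(0)=0<\psi_0(\kappa)$. Choose $j_0\in(0,\kappa)$ with $\psi_0'(j_0)=\theta>0$. Put $u_0=\delta^{j_0}$ and
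$$Z=\big(Q,\ [e]_{u_0},\ [y(t_0)]_{\rho u_0}\big).$$
This is a static $(\rho,\rho u_0,\rho)$-box with slope $0$. By $(*)$ and counting,
$$H(Z,[v]_u)=c_0-\lg|Z|=H(Q,[v]_u)+j_0.$$
Thus the last entry of $Z$ has the largest possible entropy, $j_0$, given $(Q,[v]_u)$. It therefore also has entropy $j_0$ given $(Q,[e]_{\delta^j})$ for $j\le\kappa$. Hence
$$H([e]_{\delta^j}|Z)=\psi_0(j)-\psi_0(j_0)\qquad(j_0\le j\le\kappa).\tag{15}$$

**Fixing one box.** Trim $(Z,[v]_u)$. By $(*)$, outside a negligible event, each value of $x$ has conditional probability at most $\delta^{6-2\beta}/|Z|$ given $(Z,[v]_u)$.

By Markov's inequality, and diagonalisation over rational $j$ and $\beta$, we can fix a value of $Z$ such that:

* its probability is $\gtrapprox\delta^{H(Z)}\gtrapprox\rho^3u^2$;
* conditionally on it, $[e]_{\delta^j}$ has the entropy given in (15);
* conditionally on it, the exceptional events above remain negligible.

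Condition on this value. All our refinements were $\rho$-static, so the resulting law is the product of a measure on lines and the uniform measure on a $\rho$-interval.

Translate each line by an independent uniform vector in $[0,\delta^2]^2$. This changes the averages of $h$ by $O(\delta)$. It also turns the bound for $x$ into the density bound $O(\delta^{-2\beta}/|Z|)$ for $X$, apart from negligible mass.

Now rescale $Z$. The hypotheses of Proposition 6 hold, with $\delta/\rho$ in place of $\delta$ and $(\kappa-j_0)/(1-\varepsilon/10)$ in place of $\kappa$.

**The contradiction.** Proposition 6 gives a $(\delta/\rho,1,1)$-box of cost $0$. One of its values has probability $\gtrapprox\delta/\rho$.

Undo the rescaling. We obtain a set of lines of $\lambda$-measure $\gtrapprox\delta\rho^2u^2$ that stay within $\lessapprox\delta$ of one plane during a time interval of length $\rho$. On $[0,1]$ they stay within $\lessapprox\delta/\rho$ of that plane. They therefore lie in a set $\ell_0+K\times K$ with $|K|\lessapprox\delta/\rho$. By (14),
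$$\delta^{1+3\varepsilon/10}\lessapprox\delta\rho^2u^2\lessapprox(\delta/\rho)^{1+\varepsilon}\lessapprox\delta^{1+8\varepsilon/10},$$
which is impossible. This proves Theorem 2(a), and with it Theorems 1 and 2. ∎
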